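\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem*{TheoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\V}{\mathcal{L}(\mathrm{G})}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dem}{\noindent {\bf Proof. }}
\newcommand{\fin}{\hspace*{\fill} $\square$ \vskip0.2cm}

\begin{document}

\title[The sharp H\"ormander-Mikhlin range]{The sharp range of the H\"ormander-Mikhlin theorem \\ on simple Lie groups}
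\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a noncompact simple Lie group with finite center. We determine all the differentiation orders, powers of the adjoint representation and exponents $p$ for which the H\"ormander-Mikhlin condition implies $L_p$-boundedness on the von Neumann algebra of $\G$. This divides by at least two the decay exponent in a theorem of Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate, removes their restriction on the group, and is best possible. In higher rank we characterize all admissible lengths. In rank one the symbols need not converge at infinity, and we handle them with a sharp multiplier theorem for H\"older functions on the boundary.
\end{abstract}

\maketitle

\addtolength{\parskip}{+1ex}

\section*{\bf Introduction}

A function $m$ on $\R^n \setminus \{0\}$ with $|\partial^\gamma m(\xi)| \lesssim |\xi|^{-|\gamma|}$ for $|\gamma| \le s$ is a Fourier multiplier on $L_p$ for all $1<p<\infty$ when $s = [\frac n2]+1$. This is the H\"ormander-Mikhlin theorem \cite{Ho,Mi}. For a single exponent, Calder\'on and Torchinsky \cite{CT} showed that it is enough to have $s > n|\frac1p - \frac12|$.

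When the frequencies range over a unimodular group $\G$, the multiplier $T_m: \lambda(g) \mapsto m(g)\lambda(g)$ acts on the noncommutative $L_p$ spaces of the group von Neumann algebra $\V$. Such maps have been basic in the study of approximation properties since \cite{H}, and smoothness criteria based on orthogonal cocycles were found in \cite{JMP}. Simple Lie groups require a different formulation, since in higher rank the work of Lafforgue and de la Salle \cite{LdlS} constrains the symbols at infinity. Parcet, Ricard and de la Salle \cite{PRS} gave one for special linear groups. Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT2} then improved it and extended it to most simple Lie groups.

Throughout the paper, $\G$ is a connected noncompact simple Lie group with finite center and dimension $n$. We write $d^\gamma$ for the ordered products of left-invariant derivatives along a basis of $\mathfrak g$, and $\dist$ for a left-invariant Riemannian distance. By a \emph{length} we mean a function
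$$L(g) = \min\{1, \dist(g,e)\} \, \ell(g),$$
where $\ell: \G \to [1,\infty)$ is continuous and $\ell(hgh') \approx \ell(g)$ uniformly for $g \in \G$ and $h,h'$ in any given compact set. The problem posed in \cite{CGPT2} is to decide when
\begin{equation} \tag{HM} \label{HM}
\big\| T_m: L_p(\V) \to L_p(\V) \big\|_{\mathrm{cb}} \, \le \, C \sum_{|\gamma| \le s} \big\| L(g)^{|\gamma|} d^\gamma m(g) \big\|_\infty
\end{equation}
holds for all $m \in \mathcal C^s(\G \setminus \{e\})$. The main examples are the lengths $L_\tau$ given by $\ell(g) = \|\Ad_g\|^\tau$, and the inequality gets stronger as $s$ or $\tau$ decreases. By \cite{Mau}, the set $\{\|\Ad_g\| \le R\}$ has volume comparable to $R^{\mathrm d_\G}$ times a nonnegative power of $\log R$ as $R \to \infty$, for some $\mathrm d_\G>0$. Theorem B of \cite{CGPT2} gives \eqref{HM} for $L_\tau$ and all $1<p<\infty$ when
$$s = [\tfrac n2]+1, \qquad \tau = \tau_\G := \mathrm d_\G \big/ [\tfrac{n+1}{2}], \qquad n \ge 2/\tau_\G.$$
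The last condition excludes $SL_2(\R)$. That paper also asks whether its decay at infinity is optimal \cite[Remark 3.2]{CGPT2}. Our main result gives the exact range.

\begin{TheoA}[Sharp HM theorem]
Let $s \ge 1$ be an integer, $\tau \ge 0$ and $1 < p \neq 2 < \infty$. Then \eqref{HM} holds for the length $L_\tau$ if and only if
$$\Big| \frac1p - \frac12 \Big| \, < \, s \, \min \Big\{ \frac1n, \frac{\tau}{\mathrm d_\G} \Big\}.$$
Outside this range it fails even for the ordinary operator norm. In particular, it holds for all $1<p<\infty$ if and only if $s \ge n/2$ and $s\tau \ge \mathrm d_\G/2$.
\end{TheoA}

Let us compare this with the previous results.
\begin{itemize}
\item[i)] For $s = [\frac n2]+1$, the least exponent valid for all $p$ is $\mathrm d_\G/(2s) \le \tau_\G/2$. No condition on $\G$ is needed. For $SL_N(\R)$ with any $N \ge 2$ one may take $s = [N^2/2]$ and $\tau = \frac14$, whereas $\tau_\G = \frac12$.

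\vskip3pt

\item[ii)] For $\tau = \mathrm d_\G/n$, the $L_\tau$-balls of radius $R$ have volume $R^n$ at all scales, up to logarithms. The range is then exactly the Euclidean one, $s > n|\frac1p-\frac12|$.

\vskip3pt

\item[iii)] Caspers \cite{Cas} had obtained slower decay than \cite{CGPT2} for $\K$-biinvariant symbols without singularity. He bounds $T_m$ by the $L_r$-norm of a power of the Casimir operator applied to $m$, where $\frac1r > |\frac1p-\frac12|$. Theorem A reaches this rate with no invariance, allows a singularity, and shows that the rate cannot be improved.
\end{itemize}

We can also treat arbitrary lengths. From now on we set
$$\frac1q = \Big| \frac1p - \frac12 \Big|.$$
When $\G$ has real rank one, $Q$ denotes the homogeneous dimension of its boundary $\G/\mathrm P$. For instance, $Q = k-1$ for $SO_0(k,1)$.

\begin{TheoB}[Arbitrary lengths]
Let $s \ge 1$ and $1 < p \ne 2 < \infty$. If \eqref{HM} holds for a length $L$, even with the ordinary operator norm, then
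$$s > n/q \quad \mbox{and} \quad \ell^{-s} \in L_q(\G).$$
These two conditions imply \eqref{HM} when $\G$ has real rank at least two, and when $\G$ has real rank one and $q \le Q$. In the remaining case, there is a length satisfying them for which \eqref{HM} fails.
\end{TheoB}

The threshold $q=Q$ is the one beyond which the first $L_q$-cohomology of a rank one symmetric space is nonzero \cite{Pan}. For $q>Q$, the symbols in Theorem A may have nonconstant boundary values, and no argument based on the decay of $m$ can apply. This is the main difficulty, and for $SL_2(\R)$ it occurs for every $p \neq 2$. Its solution also gives the following result, where H\"older spaces refer to the visual metric.

\begin{TheoC}[Boundary multipliers]
Let $\G$ have real rank one, $0<\alpha<1$ and $1<p<\infty$. Given $b: \G/\mathrm P \to \C$, set $m(g) = b(g\mathrm P)$. The inequality
$$\big\| T_m: L_p(\V) \to L_p(\V) \big\|_{\mathrm{cb}} \, \le \, C \, \|b\|_{\mathcal C^\alpha(\G/\mathrm P)}$$
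holds for all $b$ if and only if $|\frac1p-\frac12| < \alpha/Q$. Moreover, every smooth $b$ defines a completely bounded multiplier for all $1<p<\infty$.
\end{TheoC}

Fourier-Schur transference fails for $PSL_2(\R)$ by \cite{GPPW}, so we work in the group algebra. Our model is the Cotlar argument of Mei and Ricard for free groups \cite{MR}. We refer to \cite{GPX,Mei} for its geometric developments and to \cite{WXY} for a multiplier on $SL_2(\R)$ induced from a lattice by such results. Our symbols satisfy Cotlar's identity only up to an error, which is a bilinear multiplier. We estimate it by cutting the symmetric space into rectangles, in the spirit of \cite{Oz}, and approximating the symbol on each of them by kernels of small rank. A related use of ranks, for weak type bounds of Schur multipliers, appears in \cite{Ti}.

Section \ref{S1} contains the local and Sobolev estimates, which follow from known results by interpolation. Section \ref{S2} proves the necessary conditions and Section \ref{S3} deals with higher rank. Section \ref{S4} is devoted to the Cotlar argument. The proofs of the three theorems are completed in Section \ref{S5}.

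\section{\bf Local and Sobolev estimates} \label{S1}

Let $\K$ be a maximal compact subgroup of $\G$ and give $\mathfrak g$ the inner product defined by the Killing form and the Cartan involution. We put $\lambda(f) = \int f(g)\lambda(g) \, dg$, so that $\|\lambda(f)\|_2 = \|f\|_2$ and $T_m \lambda(f) = \lambda(mf)$. The cb-norm in \eqref{HM} is denoted by $\|m\|_{M_p}$. It is the supremum over $d$ of the norms of $\mathrm{id} \otimes T_m$ on $L_p(M_d(\C) \otimes \V)$. The sum on the right of \eqref{HM} is denoted by $\|m\|_{L,s}$.

Multiplier norms, complete or not, are invariant under left and right translations of $m$. They are lower semicontinuous under bounded pointwise limits. The adjoint of $T_m$ is $T_{\overline m}$, so we may assume $p>2$ for upper bounds and $p<2$ for lower bounds. We interpolate with $L_2$ in the following form. Given $p>2$ and $\vartheta > 2/q$, there is $p_1 \in \{4,8,16,\ldots\}$ such that for all $A>0$ and $B \ge 1$
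\begin{equation} \label{interp}
\|m\|_\infty \le A \ \mbox{ and } \ \|m\|_{M_{p_1}} \le AB \quad \Rightarrow \quad \|m\|_{M_p} \le A B^\vartheta.
\end{equation}

\subsection{The singularity at the identity}

We need two results on Schur multipliers $S_M: (A_{xy}) \mapsto (M(x,y)A_{xy})$ acting on Schatten classes. The first is \cite[Theorem 1.4]{PRS}. The second is \cite[Theorem A$'$]{CGPT1}, see also \cite[Theorem 4.1]{CGPT2}.

\begin{theorem} \label{transf}
Let $\Omega$ be a relatively compact neighborhood of $e$, let $\Sigma \supset \overline\Omega$ be open and let $p$ be an even integer. If $m$ is bounded and supported in $\Omega$, and $M(g,h) = m(gh^{-1})$, then $\|m\|_{M_p} \le C_{\Omega,\Sigma,p} \|S_M\|_{\mathrm{cb}(S_p(L_2(\Sigma)))}$.
\end{theorem}

\begin{theorem} \label{HMS}
Let $\sigma > n/2$ and $1<p<\infty$, and let $\chi \in \mathcal C_c^\infty(\R^n \setminus \{0\})$ generate the standard dyadic partition of unity. With $H^\sigma$ the $L_2$-Sobolev space, we have
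$$\|S_M\|_{\mathrm{cb}(S_p(L_2(\R^n)))} \lesssim \sup_{j \in \Z, \, x \in \R^n} \big\| \chi \, M(x+2^j \cdot,x) \big\|_{H^\sigma} + \big\| \chi \, M(x,x+2^j \cdot) \big\|_{H^\sigma}.$$
\end{theorem}

The next result combines the proof of \cite[Theorem A]{CGPT2} with interpolation.

\begin{proposition} \label{local}
There is a neighborhood $U$ of $e$ with the following property. If $s>n/q$, $m$ is supported in $U$ and $|d^\gamma m(g)| \le \dist(g,e)^{-|\gamma|}$ for $|\gamma| \le s$, then $\|m\|_{M_p} \lesssim 1$.
\end{proposition}

\dem Use exponential coordinates and let $U$ be a small ball. Coordinate derivatives are combinations of left-invariant ones with smooth coefficients, so $|\partial^\gamma m(x)| \lesssim |x|^{-|\gamma|}$ for $|\gamma| \le s$. Thus $m = \sum_i m_i(2^i \cdot)$, with $m_i$ bounded in $\mathcal C^s$ and supported in $\frac12 \le |x| \le 2$. Let $\varphi$ be smooth and supported in $|x| \le \frac14$, with integral $1$ and vanishing moments of orders $1, \ldots, s$. Put $\varphi_k = 2^{kn}\varphi(2^k\cdot)$ for $k \ge 0$, $\varphi_{-1}=0$ and
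$$m^k = \sum\nolimits_i \big( m_i * (\varphi_k - \varphi_{k-1}) \big)(2^i \cdot).$$
Then $m = \sum_{k \ge 0} m^k$ and each $m^k$ is supported in $5U$. Taylor's formula gives $|\partial^\gamma m^k(x)| \lesssim_\gamma 2^{k(|\gamma|-s)} |x|^{-|\gamma|}$ for every $\gamma$.

Let $\phi$ be a smooth cutoff with small support, equal to $1$ on $\Sigma = 6U$, and set $M^k(x,y) = \phi(x)\phi(y) m^k(\log(e^xe^{-y}))$. Since $|\log(e^xe^{-y})| \approx |x-y|$, we get
$$|\partial_{x,y}^\gamma M^k(x,y)| \lesssim_\gamma 2^{k(|\gamma|-s)}|x-y|^{-|\gamma|}.$$
By interpolation between integer orders, the Sobolev norms in Theorem \ref{HMS} are $O(2^{k(\sigma-s)})$. Schur multiplier norms depend only on the measure class. Hence Theorems \ref{transf} and \ref{HMS} give $\|m^k\|_{M_{p_1}} \lesssim 2^{k(\sigma-s)}$ for even $p_1$. Choose $\sigma > n/2$ and $\vartheta > 2/q$ with $\vartheta\sigma<s$. Then \eqref{interp} gives $\|m^k\|_{M_p} \lesssim 2^{k(\vartheta\sigma-s)}$, which is summable. \fin

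\subsection{A Sobolev inequality}

The following argument goes back to Hahn \cite{Hahn} for abelian groups. Compare with \cite{Cas} for biinvariant symbols.

\begin{proposition} \label{sobolev}
If $s>n/q$ and $m \in \mathcal C^s(\G)$, then $\|m\|_{M_p} \lesssim \sum_{|\gamma| \le s} \|d^\gamma m\|_q$.
\end{proposition}

\dem We first note that
\begin{equation} \label{hahn}
\Big\| g \mapsto \int_\G u(gh) \phi(h) \, dh \Big\|_{M_p} \le \|u\|_q \|\phi\|_{q'}.
\end{equation}
For $(p,q) = (2,\infty)$ this is a bound on the supremum. For $(p,q) = (\infty,2)$ the symbol is a coefficient of the regular representation. Multilinear interpolation gives the other cases. Now Taylor's formula along $t \mapsto g\exp(tY)$ reads
$$m(g) = \sum_{l<s} \frac{(-1)^l}{l!} \partial_Y^l m(g \exp Y) + \frac{(-1)^s}{(s-1)!} \int_0^1 t^{s-1} \partial_Y^s m(g\exp tY) \, dt.$$
Expand $\partial_Y^l$ in the operators $d^\gamma$ and average over $Y$ in a small ball. The distribution of $\exp(tY)$ has a density with $L_{q'}$-norm $O(t^{-n/q})$. The result follows from \eqref{hahn}, because $\int_0^1 t^{s-1-n/q} \, dt < \infty$. \fin

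\section{\bf Necessary conditions} \label{S2}

In this section $1<p<2$, so that $\frac1p = \frac12+\frac1q$. The letters $\varepsilon, \varepsilon'$ denote independent random variables, uniformly distributed on the unit circle. For a random element $F$ of $L_r(\V)$, put $[F]_r = (\E \|F\|_r^r)^{1/r}$. Let $F(z) = \sum_k c_k^z F_k$ be a finite sum, with $c_k>0$ and $[F_k]_p + [F_k]_4 < \infty$. The three lines theorem shows that
\begin{equation} \label{lines}
[F(\tfrac12)]_2 \gtrsim AB^{\frac12}, \ \sup_{\mathrm{Re} \, z = \frac14} [F(z)]_4 \lesssim AB^{\frac14} \quad \Rightarrow \quad \sup_{\mathrm{Re} \, z = \frac1p} [F(z)]_p \gtrsim AB^{\frac1p}.
\end{equation}

\begin{lemma} \label{bumps}
Let $h_{ji} \in \mathcal C_c(\G)$ for $1 \le j \le J$ and $1 \le i \le N_j$. Assume that $\|h_{ji}\|_1 \approx \|h_{ji}\|_2^2 \approx \delta_j$ and $N_j \delta_j \approx c$, where $\delta_{j+1} \le \delta_j/2$. Then
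$$\Big[ \sum\nolimits_{j,i} \varepsilon_{ji} \delta_j^{1/q} \lambda(h_{ji}) \Big]_p \gtrsim c^{1/2} J^{1/p}.$$
\end{lemma}

\dem We may assume that the left side is finite. Let $F(z) = \sum \varepsilon_{ji} \delta_j^{z-1/2} \lambda(h_{ji})$. Its distribution does not depend on $\mathrm{Im} \, z$, and $[F(\frac12)]_2^2 \approx cJ$. Expanding the fourth power gives $[\sum_k \varepsilon_k x_k]_4^4 \le \sum_{k,l} \|x_k^*x_l\|_2^2 + \|x_kx_l^*\|_2^2$. By Young's inequality,
$$[F(\tfrac14)]_4^4 \lesssim \sum\nolimits_{j,j'} N_jN_{j'} (\delta_j\delta_{j'})^{1/2} \min\{\delta_j,\delta_{j'}\} \lesssim c^2 \sum\nolimits_{j,j'} 2^{-|j-j'|/2} \lesssim c^2J.$$
Now apply \eqref{lines}. \fin

\begin{lemma} \label{KS}
Let $\Omega$ be a compact symmetric $\K$-biinvariant neighborhood of $e$. Convolution with $\Lambda(g) = |\Omega \cap g\Omega g^{-1}|$ is bounded on $L_2(\G)$.
\end{lemma}

\dem If $u,v \in \Omega$ and $t \in \Omega \cap g\Omega g^{-1}$, then $ugv = (ut) g (g^{-1}t^{-1}gv)$. Hence $1_{\Omega^2} * \delta_g * 1_{\Omega^2} \ge \Lambda(g)$ on $\Omega g \Omega$, and $\Lambda(g) \le |\Omega^2|^2/|\Omega g\Omega|$. Write $g \in \K \exp(H) \K$ with $H$ in the closed Weyl chamber, and let $2\rho$ be the sum of the positive roots with multiplicities. The Cartan integration formula gives $|\Omega g\Omega| \gtrsim e^{2\rho(H)}$, and then $\Lambda \in L_r(\G)$ for all $r>1$. We conclude by the Kunze-Stein phenomenon \cite{Cow}, which states that $L_r(\G) * L_2(\G) \subset L_2(\G)$ for $1 \le r<2$. \fin

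\begin{proposition} \label{necessary}
If $\|T_m\|_{L_p \to L_p} \lesssim \|m\|_{L,s}$ for all $m$, then $s>n/q$ and $\ell^{-s} \in L_q(\G)$.
\end{proposition}

\dem {\bf 1) Regularity.} Suppose $s \le n/q$ and fix a small coordinate cube. Choose $\varphi \in \mathcal C_c * \mathcal C_c$ equal to $1$ on it. Since $\lambda(\varphi) \in L_p$, we get $\|\lambda(m)\|_p = \|T_m\lambda(\varphi)\|_p \lesssim \|m\|_{\mathcal C^s}$ for $m$ supported in the cube. Cut the cube into $J$ equal slabs. In the $j$-th one, place $N_j \approx r_j^{-n}/J$ disjointly supported bumps $h_{ji}$ of height $1$ and width $r_j$ proportional to $2^{-j}/J$. The functions $\sum \varepsilon_{ji} r_j^{n/q} h_{ji}$ are bounded in $\mathcal C^s$, uniformly in $J$. Lemma \ref{bumps} with $\delta_j = r_j^n$ and $c = 1/J$ gives $J^{1/q} \lesssim 1$, a contradiction.

\noindent {\bf 2) Random symbols and test functions.} Put $w = \ell^{-s}$. Let $\varphi = \varphi_0 * \varphi_0$, where $\varphi_0 \in \mathcal C_c^\infty(\G)$ is nonnegative and $\varphi_0(e)>0$. Let $\Gamma \subset \G$ be a maximal $\delta$-separated set, with $\delta$ so small that $\sum_{x \in \Gamma} \varphi(x^{-1}g)^2 \approx 1$. Choose $\Omega$ as in Lemma \ref{KS} containing $S^{-1}S \cup SS^{-1}$, where $S = \operatorname{supp} \varphi$. The sets $\Omega y$ with $y \in \Gamma^{-1}$ cover $\G$ with bounded overlap. It is therefore enough to bound $I = \sum_{y \in Y} w(y)^q$ uniformly over finite sets $Y \subset \Gamma^{-1}$. Define
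$$m(g) = \sum_{x \in \Gamma} \varepsilon_x w(x) \varphi(x^{-1}g), \qquad f_z(g) = \sum_{y \in Y} \varepsilon'_y w(y)^{qz-1} \varphi(gy^{-1}),$$
and $F(z) = \lambda(mf_z)$. Note that the translations are taken on opposite sides.

By left invariance $|d^\gamma m| \lesssim w$, so $\|m\|_{L,s} \lesssim 1$. We have $\lambda(f_z) = \lambda(\varphi_0)\lambda(f_z^0)$, where $f_z^0$ is defined with $\varphi_0$ in place of $\varphi$. If $\mathrm{Re} \, z = \frac1p$, then $\mathrm{Re}(qz-1) = q/2$ and $\|\lambda(f_z)\|_p \le \|\lambda(\varphi_0)\|_q \|f_z^0\|_2 \lesssim I^{1/2}$. The hypothesis gives
\begin{equation} \label{upper}
\sup\nolimits_{\mathrm{Re} \, z = 1/p} \, [F(z)]_p \lesssim I^{1/2}.
\end{equation}
By independence, we also have $[F(\frac12)]_2^2 = \int_\G \E|m|^2 \, \E|f_{1/2}|^2 \approx I$.

\noindent {\bf 3) The fourth moment.} Let $\mathrm{Re} \, z = \frac14$ and $h = mf_z$. Then $|h| \lesssim V := \sum_{y \in Y} w(y)^{q/4} 1_{\Omega y}$ and $\|V\|_4^4 \lesssim I$. With $g_4 = g_1g_2^{-1}g_3$,
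$$[F(z)]_4^4 = \int_{\G^3} \E \big( h(g_1) \overline{h(g_2)} h(g_3) \overline{h(g_4)} \big) \, dg_1dg_2dg_3.$$
By unimodularity, any three of the $g_i$ may serve as variables of integration. The expectation in $\varepsilon$ vanishes unless $g_i^{-1}g_j \in \Omega$ for both pairs in one of the pairings $(12)(34)$ and $(14)(23)$. The same holds for $\varepsilon'$, with $g_ig_j^{-1}$ instead. Thus we only need to integrate $\prod_i V(g_i)$ over three sets:
\begin{itemize}
\item[(a)] $g_2^{-1}g_1 \in \Omega$ and $g_3^{-1}g_4 \in \Omega$;
\item[(b)] $g_2g_3^{-1} \in \Omega$ and $g_1g_4^{-1} \in \Omega$;
\item[(c)] $g_1g_2^{-1} \in \Omega$ and $g_2^{-1}g_3 \in \Omega$.
\end{itemize}
On (a), use $2\prod_i V(g_i) \le V(g_2)^2V(g_3)^2 + V(g_1)^2V(g_4)^2$. The two terms have the same integral, by the symmetry $(g_1,g_2,g_3,g_4) \mapsto (g_2,g_1,g_4,g_3)$. For fixed $g_2,g_3$, the admissible $g_1$ form a set of measure $\Lambda(g_2^{-1}g_3)$. By Lemma \ref{KS}, the contribution of (a) is at most
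$$\int_{\G^2} V(g_2)^2 \Lambda(g_2^{-1}g_3) V(g_3)^2 \, dg_2dg_3 \lesssim \|V\|_4^4.$$
The substitution $(g_1,g_2,g_3,g_4) \mapsto (g_3^{-1},g_2^{-1},g_1^{-1},g_4^{-1})$ turns (b) into (a), with $V(g^{-1})$ in place of $V(g)$. On (c), the four points are $ug, g, gv, ugv$ with $u,v \in \Omega$, and H\"older's inequality in $g$ gives $|\Omega|^2\|V\|_4^4$. Hence $[F(z)]_4 \lesssim I^{1/4}$.

Now \eqref{lines} and \eqref{upper} yield $I^{1/p} \lesssim I^{1/2}$. As $p<2$, this means $I \lesssim 1$. \fin

\section{\bf Higher rank groups} \label{S3}

We start with a reduction which is valid in any rank. Assume $s>n/q$, $\ell^{-s} \in L_q(\G)$ and $\|m\|_{L,s} \le 1$. Since $\ell$ is essentially constant on unit balls, $\ell(g) \to \infty$ as $g \to \infty$. By Proposition \ref{local}, we may remove a smooth truncation of $m$ near $e$. We are left with a symbol satisfying
\begin{equation} \label{reduced}
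m \in \mathcal C^s(\G), \qquad |d^\gamma m| \lesssim \ell^{-|\gamma|} \quad \mbox{for} \quad |\gamma| \le s.
\end{equation}
Only its derivatives of top order are known to be in $L_q$. In higher rank, the others are recovered from the fixed point property for affine actions on $L_q$, a special case of \cite[Theorem B]{BFGM}. We include the short proof of that case.

\begin{proposition} \label{higher}
If $\G$ has real rank at least two, $s>n/q$ and $\ell^{-s} \in L_q(\G)$, then \eqref{HM} holds.
\end{proposition}

\dem Put $R_hu = u(\cdot \, h)$. If $\mathrm H \subset \G$ is a closed connected nonamenable subgroup, there is a compactly supported continuous probability density $\mu$ on $\mathrm H$ such that $P_{\mathrm H} = \int_{\mathrm H} R_h \, \mu(h) dh$ has norm less than $1$ on $L_2(\G)$. By interpolation, the same holds on $L_q(\G)$. We claim that
\begin{equation} \label{poincare}
\|u\|_q \lesssim \|\nabla u\|_q \quad \mbox{for} \quad u \in \mathcal C^1(\G) \cap \mathcal C_0(\G).
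\end{equation}
Indeed, $P_\G^ku \to 0$ uniformly. For $u \in \mathcal C_c(\G)$ this holds because $P_\G$ maps $L_q$ to $L_\infty$, and it extends to $\mathcal C_0(\G)$ by density. Thus $u = \sum_{k \ge 0} P_\G^k(u - P_\G u)$, while $\|u - P_\G u\|_q \lesssim \|\nabla u\|_q$. Let $m$ satisfy \eqref{reduced}. Downward induction with \eqref{poincare} gives $\|d^\gamma m\|_q \lesssim 1$ for $1 \le |\gamma| \le s$.

In particular, $h \cdot v = R_hv + m - R_hm$ is a continuous affine action of $\G$ on $L_q(\G)$. Let $\G = \K \mathrm A \mathrm N$ be an Iwasawa decomposition. Take a restricted root $\beta$ and let $\mathrm H$ be an associated subgroup locally isomorphic to $SL_2(\R)$. The strict contraction $v \mapsto \int_{\mathrm H} h \cdot v \, \mu(h) dh$ has a unique fixed point $v$. It is fixed by the centralizer of $\mathrm H$, which contains the nontrivial subgroup $\exp(\ker\beta)$ of $\mathrm A$.

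An element $a \in \mathrm A \setminus \{e\}$ has at most one fixed point, because $R_a$ has no nonzero invariant vector in $L_q(\G)$. So if $a$ fixes $v$, its centralizer does too. It follows that $\mathrm A$ fixes $v$, and then that the centralizer of every $a \in \mathrm A \setminus \{e\}$ fixes $v$. Every root has a nontrivial kernel, so these centralizers generate $\G$. Therefore $m-v$ is a constant $c$. The function $m-c$ is Lipschitz and belongs to $L_q$, so it vanishes at infinity. Thus $|c| \le \|m\|_\infty$, and $\|m-c\|_q \lesssim 1$ by \eqref{poincare}. Apply Proposition \ref{sobolev} to $m-c$. \fin

\section{\bf An approximate Cotlar identity} \label{S4}

\subsection{The error term}

Given a function $\Phi(x,y,x')$ on a product of three sets, consider its factorizations $\Phi = \mathsf a(x) \mathsf b(y) \mathsf c(x')$. Here $\mathsf c(x')$ is a vector in a Hilbert space $\mathcal H'$, $\mathsf b(y): \mathcal H' \to \mathcal H$ is an operator and $\mathsf a(x) \in \mathcal H^*$. Define
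$$\|\Phi\|_{\mathrm h} = \inf \ \sup\|\mathsf a(x)\| \, \sup\|\mathsf b(y)\| \, \sup\|\mathsf c(x')\|.$$
This is the extended Haagerup norm. Direct sums and tensor products show that it is countably subadditive and submultiplicative. Transposition shows that it is invariant under $x \leftrightarrow x'$. It does not increase when a variable is composed with a map. For a kernel depending on only two of the variables, it is the usual norm of factorization through Hilbert space. John's theorem, applied to the span of the rows, then gives
\begin{equation} \label{john}
\|\Phi\|_{\mathrm h} \le (\operatorname{rank} \Phi)^{1/2} \|\Phi\|_\infty.
\end{equation}

A \emph{matching} is a function $\sum_\beta 1_{E_\beta \times F_\beta}$, where the $E_\beta$ are pairwise disjoint and so are the $F_\beta$. Taking direct sums, we see that
\begin{equation} \label{blocks}
\Big\| \sum\nolimits_\beta 1_{E_\beta}(x) \Phi_\beta(x,y,x') 1_{F_\beta}(x') \Big\|_{\mathrm h} \le \sup\nolimits_\beta \|\Phi_\beta\|_{\mathrm h}.
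\end{equation}
The same holds for kernels in any two of the variables and matchings in those variables.

\begin{lemma} \label{cotlar}
Let $m: \G \to \R$ be bounded and continuous. Set $M(x,y) = m(x^{-1}y)$ and
$$\Phi(x,y,x') = \big( M(x,y) - M(x,x') \big) \big( M(x',y) - M(x',x) \big).$$
Then $\|m\|_{M_p} \lesssim_p \|m\|_\infty + \|\Phi\|_{\mathrm h}^{1/2}$ for $2 \le p<\infty$.
\end{lemma}

\dem Let $f,f' \in L_2(\G;M_d(\C))$ be such that $\lambda(f)$ and $\lambda(f')$ are bounded. Put
$$\mathcal K(x,x') = \int_\G \Phi(x,y,x') f(x^{-1}y) f'(y^{-1}x') \, dy.$$
Since $\Phi$ is left-invariant, $\mathcal K(x,x') = B(x^{-1}x')$ for some $B = B(f,f')$. We claim that
\begin{equation} \label{bilinear}
\|\lambda(B)\|_p \le \|\Phi\|_{\mathrm h} \|\lambda(f)\|_{2p} \|\lambda(f')\|_{2p} \quad \mbox{for} \quad 2 \le p \le \infty.
\end{equation}
The operator $R_f$ with kernel $f(x^{-1}y)$ is unitarily equivalent to $\lambda(f)$. For the moment, replace $\Phi$ by a product $\mathsf{abc}$ of countably valued Borel maps bounded by $1$. Then $\mathcal K$ is the kernel of $\mathsf a (R_f \otimes 1) \mathsf b (R_{f'} \otimes 1) \mathsf c$, which has norm at most $\|\lambda(f)\|_\infty\|\lambda(f')\|_\infty$. The row $\mathcal K(e,\cdot)$ is the product of the row $(f(y) \otimes \mathsf a(e)\mathsf b(y))_y$ by $(R_{f'} \otimes 1)\mathsf c$. Its Hilbert-Schmidt norm is thus at most $\|f\|_2\|\lambda(f')\|_\infty$. Likewise $\|\mathcal K(\cdot,e)\|_2 \le \|\lambda(f)\|_\infty\|f'\|_2$.

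To return to our continuous $\Phi$, compose each variable with countably valued Borel maps tending to the identity. The kernels converge boundedly and pointwise, so the three estimates persist with constant $\|\Phi\|_{\mathrm h}$. They say that $B$ maps $L_\infty \times L_\infty \to L_\infty$, $L_2 \times L_\infty \to L_2$ and $L_\infty \times L_2 \to L_2$. Interpolating the last two gives \eqref{bilinear} for $p=2$, and a second interpolation gives the claim.

Now let $F = \lambda(f)$ with $f \in \mathcal C_c(\G;M_d(\C))$ and $\|F\|_{2p}=1$. Put $f^*(g) = f(g^{-1})^*$ and $\check m(g) = m(g^{-1})$. As $m$ is real, $T_{\check m}(F^*) = (T_mF)^*$ and $\|\check m\|_{M_p} = \|m\|_{M_p}$. Expanding $\Phi$ gives
$$T_mF (T_mF)^* = T_m\big(F (T_mF)^*\big) + T_{\check m}\big((T_mF) F^*\big) - T_mT_{\check m}(FF^*) + \lambda(B(f,f^*)).$$
Hence the finite number $t = \|T_mF\|_{2p}$ satisfies $t^2 \le 2\|m\|_{M_p} t + \|m\|_{M_p}^2 + \|\Phi\|_{\mathrm h}$. This yields $\|m\|_{M_{2p}} \le 3\|m\|_{M_p} + \|\Phi\|_{\mathrm h}^{1/2}$. Iterate from $p=2$ and interpolate. \fin

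\subsection{Rectangles in the symmetric space}

From now on $\G$ has real rank one. Let $X = \G/\K$, with base point $o$ and compactification $\overline X = X \cup \partial X$. Write $\mathrm A = \{a_t\}$ and $\mathfrak g = \bigoplus_{|i| \le \kappa} \mathfrak g_i$, where $\kappa \in \{1,2\}$, every $\mathfrak g_i$ is nonzero and $\Ad_{a_t} = e^{it}$ on $\mathfrak g_i$. (Here $i$ is an integer.) We normalize the distance $d$ on $X$ so that $a_to$ is a unit speed geodesic, going from $\xi_-$ to $\xi_+$. The stabilizer of $\xi_+$ is $\mathrm P$, and $Q = \dim \mathfrak g_1 + 2\dim \mathfrak g_2$.

In metric expressions, $g \in \G$ stands for $go$, and functions on $X$ are viewed as functions on $\G$. Put $|g| = d(g,o)$. Balls of radius $R \ge 1$ have volume $\approx e^{QR}$ and $\|\Ad_g\| = e^{\kappa|g|}$, so $\mathrm d_\G = Q/\kappa$.

The Gromov product is $(x|y)_z = \frac12(d(x,z)+d(y,z)-d(x,y))$, and the visual metric on $\partial X$ is $e^{-(\xi|\xi')_o}$. We use the following standard consequences of hyperbolicity. First, $(x|y)_z = d(z,[x,y]) + O(1)$. Next, $(x|x')_z \ge \min\{(x|y)_z, (y|x')_z\} - O(1)$. Finally, the points of $[z,x]$ and $[z,y]$ at distance $t \le (x|y)_z$ from $z$ are at distance at most a constant $\delta$ from each other. We also need the identity
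\begin{equation} \label{gromov}
(y|y')_x = d(x,z) + (y|y')_z - (x|y)_z - (x|y')_z.
\end{equation}

\begin{lemma} \label{rectangles}
For each $z \in X$ we have $1 = \sum_{i \ge 0} \Delta_i^z$ on $X \times X$, where each $\Delta_i^z$ is a signed sum of $O(1)$ matchings with $O(e^{Qi})$ rectangles. Each rectangle $E \times F$ has a center $\zeta \in X$ with $d(z,\zeta)=i$. For all $(x,x') \in E \times F$ we have $d(z,x), d(z,x') \ge i$, and $\zeta$ is within $O(1)$ of the three sides of the triangle $(z,x,x')$. The constants depend only on $X$.
\end{lemma}

\dem Fix a maximal $1$-separated subset of the sphere of radius $i$ about $z$. If $d(z,x) \ge i$, choose a point $x_i$ of this set within $1$ of the point where $[z,x]$ meets the sphere. Let $\chi_i(x,x') = 1$ if $x_i, x_i'$ are defined and $d(x_i,x_i') \le \delta+2$, and let $\chi_i(x,x')=0$ otherwise. Then $\chi_i=1$ when $(x|x')_z \ge i$, while $\chi_i=1$ forces $(x|x')_z \ge i - O(1)$. So the functions $\Delta_i^z = \chi_i - \chi_{i+1}$ add up to $1$.

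On the support of $\Delta_i^z$ we have $(x|x')_z = i+O(1)$ and $d(x_i,x_i') = O(1)$. Its value depends only on the labels $(x_i,x_{i+1})$ and $(x'_i,x'_{i+1})$, whose second entries may be undefined. By volume comparison, each label is related to $O(1)$ labels. A bipartite graph of bounded degree is a disjoint union of boundedly many matchings. We take $\zeta = x_i$. \fin

\begin{proposition} \label{key}
Let $v: X \to \C$ be continuous, $j \ge 0$ and $N \ge 1$. Assume:
\begin{itemize}
\item[(a)] $|v| \lesssim 1$ and $|v(y)-v(y')| \lesssim e^{j - (y|y')_o}$.
\item[(b)] Whenever $E \subset \G$, $Y \subset X$ and $z \in X$ satisfy $(x|y)_z \le R$ on $E \times Y$, and $0<\eta \le 1$, the kernel $v(x^{-1}y)$ on $E \times Y$ is uniformly within $\eta$ of a kernel of rank at most $C_RN/\eta$.
\end{itemize}
Then $\|v\|_{M_p} \lesssim_p (1+j)^{3/2} N^{1/2}$ for $2 \le p<\infty$.
\end{proposition}

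\dem We may assume that $v$ is real. Let $M$ and $\Phi$ be associated to $v$ as in Lemma \ref{cotlar}. We have to show that $\|\Phi\|_{\mathrm h} \lesssim (1+j)^3N$.

\noindent {\bf 1) Differences on a rectangle.} Put $\omega(t) = N^{1/2} \min\{1, e^{(j-t)/2}\}$. Let $E,Y,z,R$ be as in (b). Let $W \subset Y \times Y$ be such that $(y|y')_x \ge t$ for $x \in E$ and $(y,y') \in W$. Then
\begin{equation} \label{difference}
\big\| M(x,y) - M(x,y') \big\|_{\mathrm h} \lesssim_R \omega(t) \quad \mbox{as a kernel on } E \times W.
\end{equation}
Indeed, by (a) this kernel is $O(\eta)$, where $\eta = \min\{1,e^{j-t}\}$. By (b), it is within $O(2^{-l}\eta)$ of a kernel $\Theta_l$ of rank $O(2^lN/\eta)$, and we may take $\Theta_0=0$. By \eqref{john}, $\|\Theta_{l+1}-\Theta_l\|_{\mathrm h} \lesssim 2^{-l/2}(N\eta)^{1/2}$. Summing in $l \ge 0$ gives \eqref{difference}.

\noindent {\bf 2) Localization of $x$ and $x'$.} Multiply $\Phi$ by $1 = \sum_i \Delta_i^o(x,x')$. Cut each rectangle of $\Delta_i^o$ according to the integer parts $r, r' \ge 0$ of $|x|-i$ and $|x'|-i$. Once $r,r'$ are fixed, each of $x$ and $x'$ determines $i$. So the resulting rectangles, for all $i$ together, form $O(1)$ matchings. Let $E \times F$ be one of them and $z$ its center. On it we have
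$$d(x,z) = r+O(1), \qquad d(x',z) = r'+O(1), \qquad (x|x')_z = O(1).$$
We shall prove that
\begin{equation} \label{goal}
\big\| \Phi|_{E \times \G \times F} \big\|_{\mathrm h} \lesssim (1+r+r') \, N \min\big\{1, e^{(2j-r-r')/2}\big\}.
\end{equation}
The sum of these bounds over $r,r'$ is $O((1+j)^3N)$, so this suffices by \eqref{blocks}.

\noindent {\bf 3) Localization of $y$.} Multiply by $1 = \sum_{i,i'} \Delta_i^z(x,y) \Delta_{i'}^z(y,x')$. A nonzero term has $i \le r+O(1)$ and $i' \le r'+O(1)$. It also has $\min\{i,i'\} = O(1)$, because $(x|x')_z = O(1)$. Thus there are $O(1+r+r')$ terms. Since $\Phi(x,y,x') = \Phi(x',y,x)$, it is enough to treat those with $i = O(1)$.

In that case $\Delta_i^z$ has $O(1)$ rectangles. After shrinking $E$, we may thus restrict $y$ to a set $Y$ with $(x|y)_z = O(1)$ on $E \times Y$. We may also replace $\Delta_{i'}^z$ by one of its matchings $\Theta = \sum_\beta 1_{Y_\beta \times F_\beta}$, restricted to $Y \times F$. Denote the centers by $\zeta_\beta$. Set $\zeta(y) = \zeta_\beta$ on $Y_\beta$ and $\zeta'(x') = \zeta_\beta$ on $F_\beta$. These functions agree on the support of $\Theta$. Therefore $\Theta\Phi = (D_1 - D_2)(\Theta D_3 - \Theta D_4)$, where
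\begin{align*}
D_1 &= M(x,y) - M(x,\zeta(y)), & D_2 &= M(x,x') - M(x,\zeta'(x')), \\
D_3 &= M(x',y) - M(x',z), & D_4 &= M(x',x) - M(x',z).
\end{align*}
Each of these four functions depends on two variables only.

The points $\zeta(y)$ and $\zeta'(x')$ are within $O(1)$ of $[z,y]$ and $[z,x']$ respectively. So their Gromov products with $x$ at $z$ are $O(1)$. By \eqref{gromov}, both $(y|\zeta(y))_x$ and $(x'|\zeta'(x'))_x$ equal $r+i'+O(1)$. Hence \eqref{difference} gives
$$\|D_1\|_{\mathrm h} + \|D_2\|_{\mathrm h} \lesssim \omega(r+i').$$
On $Y_\beta \times F_\beta$, both $(x'|y)_{\zeta_\beta}$ and $(x'|z)_{\zeta_\beta}$ are $O(1)$, and $(y|z)_{x'} = r'-i'+O(1)$. Apply \eqref{difference} with the point $\zeta_\beta$, and then \eqref{blocks}. This gives $\|\Theta D_3\|_{\mathrm h} \lesssim \omega(r'-i')$. Finally, $\|\Theta\|_{\mathrm h} \le 1$ and $(x|z)_{x'} = r'+O(1)$, so $\|\Theta D_4\|_{\mathrm h} \lesssim \omega(r') \le \omega(r'-i')$. Altogether,
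$$\|\Theta\Phi\|_{\mathrm h} \lesssim \omega(r+i') \, \omega(r'-i') \le N \min\big\{1, e^{(2j-r-r')/2}\big\}.$$
This proves \eqref{goal}. \fin

\section{\bf Rank one groups} \label{S5}

\subsection{Smooth bumps at infinity}

By the triangle inequality, a unit speed geodesic $c$ from $y$ to $y'$ satisfies $|c(t)| \ge (y|y')_o + |t-t_0|$ for some $t_0$. Integrating along it, we get for $\alpha>0$
\begin{equation} \label{holder}
|\nabla u(y)| \le e^{-\alpha|y|} \mbox{ on } X \quad \Rightarrow \quad |u(y)-u(y')| \le \tfrac2\alpha \, e^{-\alpha(y|y')_o}.
\end{equation}
Such a function extends continuously to $\overline X$, with boundary values in $\mathcal C^\alpha$.

Let $\mathcal S \simeq \R^D$ be the space of symmetric operators on $\mathfrak g$, with orthonormal coordinates. Consider the Satake map
$$\iota: X \to [-1,1]^D \subset \mathcal S, \qquad \iota(go) = \Ad_g\Ad_g^* \big/ \tr(\Ad_g\Ad_g^*).$$

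\begin{lemma} \label{satake}
The map $\iota$ extends continuously to $\overline X$ and embeds $\partial X$ smoothly. If $\psi = \Psi \circ \iota$ with $\Psi \in \mathcal C^\infty(\mathcal S)$, then:
\begin{itemize}
\item[i)] $|d^\gamma\psi(g)| \lesssim_\gamma e^{-|g|}$ for $|\gamma| \ge 1$.
\item[ii)] Given $R>0$ and $g,h \in \G$, there is a function $F$ with $\psi(g^{-1}y) = F(\iota(h^{-1}y))$ whenever $(g|y)_h \le R$. Its norm in $\mathcal C^D([-1,1]^D)$ is bounded in terms of $R$ and $\Psi$ only.
\end{itemize}
\end{lemma}

\dem Let $\Pi$ be the orthogonal projection onto $\mathfrak g_\kappa$, so that $e^{-\kappa t}\Ad_{a_t} = \Pi + O(e^{-t})$. Write $h = \bar n a k$ in the Iwasawa decomposition with $\bar n \in \exp(\bigoplus_{i<0}\mathfrak g_i)$. Then $\Pi\Ad_{\bar n} = \Pi$, so $\Pi\Ad_h\Ad_h^*\Pi$ is a positive multiple of $\Pi$. Consequently
$$\iota(a_tho) = \Pi/\tr\Pi + O(e^{-t}),$$
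locally uniformly in $h$ and together with all derivatives in $h$. The Cartan decomposition and $\K$-equivariance give i), and \eqref{holder} gives the extension. On the boundary, $\iota(k\xi_+) = \Ad_k\Pi\Ad_k^*/\tr\Pi$. This equivariant map is injective, since the normalizer of $\mathfrak g_\kappa$ is the maximal subgroup $\mathrm P$. Hence it is an embedding.

For ii), put $S = \iota(h^{-1}y)$ and $T = \Ad_{g^{-1}h}/\|\Ad_{g^{-1}h}\|$. Then $\iota(g^{-1}y) = TST^*/\tr(TST^*)$. Since $\tr(\Ad_g\Ad_g^*) \approx e^{2\kappa|g|}$, we have
$$\tr(TST^*) \approx e^{2\kappa(d(g,y)-d(g,h)-d(h,y))} = e^{-4\kappa(g|y)_h}.$$
So this trace is at least some $c_R>0$. Take $F(S) = \chi(\tr TST^*) \, \Psi(TST^*/\tr TST^*)$, where $\chi$ is smooth, vanishes below $c_R/2$ and equals $1$ above $c_R$. \fin

We shall combine ii) with an elementary fact:
\begin{equation} \label{taylor}
\begin{array}{c} \mbox{a bounded subset of $\mathcal C^D([-1,1]^D)$ is uniformly within $\eta$} \\ \mbox{of a space of functions of dimension $O(1/\eta)$.} \end{array}
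\end{equation}
To see it, use Taylor polynomials of degree less than $D$ on cubes of side $\approx \eta^{1/D}$.

Fix $\Psi \ge 0$, positive at $\iota(\xi_+)$ and vanishing near $\iota(\xi_-)$, and let $\psi = \Psi \circ \iota$. Then $(y|a_{-t})_o = O(1)$ for $y \in \operatorname{supp}\psi$ and $t \ge 0$. For $j \ge 0$ and $k \in \K$, define
$$\psi_{jk}(y) = \psi\big((ka_j)^{-1}y\big).$$
On its support, $ka_jo$ is within $O(1)$ of $[o,y]$, and in particular $|y| \ge j-O(1)$. By left invariance, $|d^\gamma\psi_{jk}(g)| \lesssim \min\{1,e^{j-|g|}\}$ for $|\gamma| \ge 1$. Give $\K$ its Haar probability measure. The growth of spheres shows that
\begin{equation} \label{shadow}
\big| \big\{ k \in \K : d(ka_j,[o,y]) \le R \big\} \big| \lesssim_R e^{-Qj} \quad \mbox{for} \quad y \in \overline X.
\end{equation}
Let $\nu$ be the $\K$-invariant probability measure on $\partial X$. For $\xi \in \partial X$ and $r=1,2$,
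\begin{equation} \label{mass}
\int_\K \psi_{jk}(\xi)^r \, dk = \int_{\partial X} \psi(a_{-j}\xi')^r \, d\nu(\xi') \approx e^{-Qj}.
\end{equation}
The upper bound comes from \eqref{shadow}. The lower bound holds because the Jacobian of $a_j$ on $\partial X$ is at least $e^{-Qj}$. We denote by $Z_j$ the value of \eqref{mass} for $r=1$.

\subsection{Extension of boundary values}

\begin{proposition} \label{extension}
Let $Q/q<\alpha<1$ and $\|b\|_{\mathcal C^\alpha(\partial X)} \le 1$. There is $u \in \mathcal C(\overline X)$, smooth on $X$ and equal to $b$ on $\partial X$, such that
$$\|u\|_{M_p} \lesssim 1 \quad \mbox{and} \quad |d^\gamma u(g)| \lesssim_\gamma e^{-\alpha|g|} \ \mbox{ for } \ |\gamma| \ge 1.$$
\end{proposition}

\dem {\bf 1) Construction.} Let $u = \sum_{j \ge 0} u_j$, where $u_0 = Z_0^{-1}\int_\K b(k\xi_+)\psi_{0k} \, dk$ and
$$u_j = \frac{1}{Z_jZ_{j-1}} \int_{\K^2} \big( b(k\xi_+) - b(k'\xi_+) \big) \, \psi_{jk} \, \psi_{j-1,k'} \, dk \, dk' \quad \mbox{for} \quad j \ge 1.$$
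On $\partial X$ we have $u_0+\cdots+u_j = Z_j^{-1}\int_\K b(k\xi_+)\psi_{jk} \, dk$, which tends to $b$. The product $\psi_{jk}\psi_{j-1,k'}$ vanishes identically unless $d(ka_j,k'a_j) = O(1)$. In that case $|b(k\xi_+)-b(k'\xi_+)| \lesssim e^{-\alpha j}$. Hence
\begin{equation} \label{vj}
v_j := e^{\alpha j}u_j = \int_{\K^2} c_j(k,k') \, \psi_{jk} \, \psi_{j-1,k'} \, dk \, dk' \quad \mbox{with} \quad |c_j| \lesssim e^{2Qj}.
\end{equation}
For $j=0$ the last factor is absent, which changes nothing below. By \eqref{shadow}, $|v_j| \lesssim 1$ and $|d^\gamma v_j(g)| \lesssim e^{j-|g|}$ for $|\gamma| \ge 1$. Moreover, $v_j$ vanishes for $|g| \le j-O(1)$. So the series converges uniformly, and since $\alpha<1$,
$$|d^\gamma u(g)| \lesssim \sum\nolimits_{j \le |g|+O(1)} e^{-\alpha j}e^{j-|g|} \lesssim e^{-\alpha|g|}.$$

\noindent {\bf 2) Approximation by small rank.} By \eqref{holder}, $v_j$ satisfies condition (a) of Proposition \ref{key}. We check (b) with $N = e^{Qj}$. Let $(x|y)_z \le R$ on $E \times Y$, and allow constants to depend on $R$. Take a maximal $1$-separated set of points $ho$ in the closed ball of radius $j$ about $z$. It has $O(e^{Qj})$ elements. Partition $Y$ into sets $Y_h$ so that, for $y \in Y_h$, the point of $[z,y]$ at distance $\min\{j,d(z,y)\}$ from $z$ is within $1$ of $ho$. It suffices to approximate the kernel on each $E \times Y_h$ with rank $O(1/\eta)$.

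For $x \in E$ and $y \in Y_h$, we have $d(x,y) = d(x,z)+d(z,h)+d(h,y)+O(1)$. Hence
\begin{equation} \label{cell}
(x|y)_h = O(1) \quad \mbox{and} \quad d(x,h) \ge \min\{j,d(x,y)\} - O(1).
\end{equation}
Fix $x \in E$. Suppose that $\psi_{jk}(x^{-1}y_0) \ne 0$ for some $y_0 \in Y_h$, and put $g = xka_j$. Both $go$ and $ho$ are within $O(1)$ of $[x,y_0]$. By \eqref{cell}, $d(x,g) = j \le d(x,h)+O(1)$. Thus $go$ is within $O(1)$ of $[x,h]$.

This has two consequences. By \eqref{shadow}, these $k$ form a set of measure $O(e^{-Qj})$. Also, $(g|y)_h \le (x|y)_h + O(1) = O(1)$ for \emph{every} $y \in Y_h$, so Lemma \ref{satake} ii) applies to $\psi_{jk}(x^{-1}y) = \psi(g^{-1}y)$ on all of $Y_h$. The same holds for $\psi_{j-1,k'}$. Inserting this in \eqref{vj}, we obtain
$$v_j(x^{-1}y) = F_{x,h}(\iota(h^{-1}y)) \quad \mbox{for} \quad y \in Y_h, \qquad \|F_{x,h}\|_{\mathcal C^D} \lesssim 1.$$
Now \eqref{taylor} gives the required approximation.

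\noindent {\bf 3) Summation.} Choose $\vartheta>2/q$ with $\vartheta Q/2<\alpha$. Proposition \ref{key} and \eqref{interp} give
$$\|u\|_{M_p} \lesssim \sum\nolimits_{j \ge 0} e^{-\alpha j} \big( (1+j)^{3/2}e^{Qj/2} \big)^\vartheta < \infty.$$
This completes the proof. \fin

The same bumps provide the counterexamples that we still need.

\begin{lemma} \label{counter}
Let $p<2$ and $q>Q$. For every $J \ge 1$ there is $u_J \in \mathcal C(\overline X)$, smooth on $X$, with $|u_J| \lesssim 1$ and
$$|d^\gamma u_J(g)| \lesssim_\gamma (1+|g|)^{-1/2}e^{-Q|g|/q} \quad \mbox{for} \quad |\gamma| \ge 1,$$
such that both symbols $u_J(go)$ and $u_J(g\xi_+)$ have multiplier norm $\gtrsim J^{1/q}$ on $L_p(\V)$.
\end{lemma}

\dem For $1 \le j \le J$, choose $k_{ji} \in \K$ so that the points $k_{ji}a_jo$ form a maximal $1$-separated subset of the sphere of radius $j$. There are $N_j \approx e^{Qj}$ of them, and the supports of the $\psi_{jk_{ji}}$ have bounded overlap for each $j$. Put
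$$u_J = J^{-1/2} \sum\nolimits_{j,i} \varepsilon_{ji} \, e^{-Qj/q} \, \psi_{jk_{ji}}.$$
It is uniformly bounded, and $|d^\gamma u_J(g)| \lesssim \sum_{1 \le j \le |g|+O(1)} j^{-1/2}e^{-Qj/q}e^{j-|g|}$. This gives the stated estimate, because $Q/q<1$.

Let $\varphi \in \mathcal C_c * \mathcal C_c$ be nonnegative, nonzero and left $\K$-invariant. By \eqref{mass}, the functions $h_{ji}(g) = \varphi(g)\psi_{jk_{ji}}(g\xi_+)$ satisfy Lemma \ref{bumps} with $\delta_j = e^{-Qj}$ and $c=1$. So for some choice of $\varepsilon$, the multiplier with symbol $u_J(g\xi_+)$ maps $\lambda(\varphi) \in L_p$ to an element of norm $\gtrsim J^{1/p-1/2}$. Finally, $u_J(g\xi_+) = \lim_{t \to \infty} u_J(ga_to)$ is a limit of right translates of $u_J(go)$. \fin

\subsection{Proofs of the main results} \

\noindent {\bf Proof of Theorem C. } The case $p=2$ is trivial. If $\alpha>Q/q$, take $u$ from Proposition \ref{extension}. Then $b(g\xi_+) = \lim_{t \to \infty} u(ga_to)$, so the inequality holds. Suppose instead that it holds for some $p$ with $Q/q \ge \alpha$. By duality and interpolation with $L_2$, it then holds for the exponent $p<2$ with $Q/q = \alpha$. This contradicts Lemma \ref{counter} and \eqref{holder}.

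If $b$ is smooth, Lemma \ref{satake} allows us to write it as the boundary value of $v = \Psi \circ \iota$ for some smooth $\Psi$. Proposition \ref{key} applies to $v$ with $j=0$ and $N=1$. Indeed, (a) follows from Lemma \ref{satake} i) and \eqref{holder}, and (b) from Lemma \ref{satake} ii) with $ho=z$ and \eqref{taylor}. We pass to the boundary as before. \fin

\noindent {\bf Proof of Theorem B. } Necessity is Proposition \ref{necessary}, and the higher rank case is Proposition \ref{higher}. In rank one with $q>Q$, define $\ell$ by
$$\ell(g)^{-s} = (1+|g|)^{-1/2}e^{-Q|g|/q}.$$
This function is in $L_q(\G)$ because $q>2$, and \eqref{HM} fails by Lemma \ref{counter}.

Now let $\G$ have rank one, $s>n/q$ and $\ell^{-s} \in L_q(\G)$, and let $m$ satisfy \eqref{reduced}. Put $w(t) = \ell(a_t)^{-s}$, so that $\ell(g)^{-s} \approx w(|g|)$. Since $w$ is essentially constant on unit intervals,
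\begin{equation} \label{class}
e^{Qt/q}w(t) \in L_q(\R_+) \quad \mbox{and} \quad e^{Qt/q}w(t) \to 0 \ \mbox{ as } \ t \to \infty.
\end{equation}
By Young's inequality, the operator $\mathcal Iw(t) = \int_t^\infty w$ preserves \eqref{class}. So $W = \sum_{l=0}^s \mathcal I^lw$ satisfies it too. The derivatives of $m$ of positive order vanish at infinity. Integrating them along the curves $t \mapsto ka_tk'$, we get $|d^\gamma m(g)| \lesssim \mathcal I^{s-|\gamma|}w(|g|)$ for $1 \le |\gamma| \le s$.

By \eqref{holder}, the function $m^\K(go) = \int_\K m(gk) \, dk$ extends continuously to $\overline X$. Let $b$ be its boundary value. As $\K$ is compact and connected, $|m-m^\K| \lesssim \mathcal I^{s-1}w(|g|)$. One more radial integration gives, for $g = ka_tk'$ with $t \ge 0$,
\begin{equation} \label{tails}
|m(g) - b(k\xi_+)| + \sum\nolimits_{1 \le |\gamma| \le s} |d^\gamma m(g)| \lesssim W(|g|).
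\end{equation}

Assume $q \le Q$, so that $e^tW(t) \to 0$. Let $g \in \G$ and $Y \in \mathfrak g_{-1}$. The curve $g\exp(rY)a_t = ga_t\exp(re^tY)$, $0 \le r \le 1$, has length $O(e^t)$ and stays at distance $t+O(1)$ from $o$. Integrating along it and letting $t \to \infty$ gives $b(g\exp(Y)\xi_+) = b(g\xi_+)$. Since $\mathrm P$ and $\exp\mathfrak g_{-1}$ generate $\G$, the function $b$ is a constant $c$, and $|c| \le \|m\|_\infty$. By \eqref{tails} and Proposition \ref{sobolev}, $\|m-c\|_{M_p} \lesssim 1$. \fin

\noindent {\bf Proof of Theorem A. } Here $\G$ has any rank. By the volume growth of $\Ad$-balls, $\|\Ad_g\|^{-s\tau}$ is in $L_q(\G)$ if and only if $s\tau>\mathrm d_\G/q$. So Theorem B gives everything except sufficiency in rank one for $q>Q$.

In that case $\kappa s\tau>Q/q$, and we may choose $\alpha$ with $Q/q<\alpha<\min\{1,\kappa s\tau\}$. Let $m$ satisfy \eqref{reduced}. Then \eqref{tails} holds with $W(t) \lesssim e^{-\alpha t}$, and $\|b\|_{\mathcal C^\alpha} \lesssim 1$ by \eqref{holder}. Let $u$ be the extension of $b$ given by Proposition \ref{extension}. Radial integration gives $|u(ka_to) - b(k\xi_+)| \lesssim e^{-\alpha t}$. Therefore
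$$|d^\gamma(m-u)(g)| \lesssim e^{-\alpha|g|} \quad \mbox{for} \quad 0 \le |\gamma| \le s.$$
The right side is in $L_q(\G)$. Proposition \ref{sobolev} gives $\|m-u\|_{M_p} \lesssim 1$, and we already know that $\|u\|_{M_p} \lesssim 1$. \fin

\begin{remark}
The length used in \cite{CGPT2} vanishes on the whole center of $\G$. This makes no difference. By translation invariance, Proposition \ref{local} allows a singularity at each point of a fixed finite set.
\end{remark}

\begin{remark}
For general lengths, one borderline case is not decided here. In rank one with $q>Q$ and $s>n/q$, the condition $\ell^{-s} \in L_q(\G)$ is necessary but not sufficient. The condition $\ell^{-s} \in L_r(\G)$ for some $r<q$ is sufficient by Theorem A, since it forces $\ell(g)^{-s} \lesssim e^{-Q|g|/r}$. We do not have an exact criterion between the two. The gap does not affect the lengths $L_\tau$.
\end{remark}

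\begin{remark}
The counterexamples in Proposition \ref{necessary} oscillate rapidly under left translations, which \eqref{HM} permits. They give no information on the optimal decay of $\K$-biinvariant symbols, the class studied in \cite{Cas} and in the rigidity theorems of \cite{LdlS,PRS}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BFGM} U. Bader, A. Furman, T. Gelander and N. Monod, Property (T) and rigidity for actions on Banach spaces. Acta Math. \textbf{198} (2007), 57--105.

\bibitem{CT} A.P. Calder\'on and A. Torchinsky, Parabolic maximal functions associated with a distribution II. Adv. Math. \textbf{24} (1977), 101--171.

\bibitem{Cas} M. Caspers, A Sobolev estimate for radial $L^p$-multipliers on a class of semi-simple Lie groups. Trans. Amer. Math. Soc. \textbf{376} (2023). arXiv:2302.08602.

\bibitem{CGPT1} J.M. Conde-Alonso, A.M. Gonz\'alez-P\'erez, J. Parcet and E. Tablate, Schur multipliers in Schatten-von Neumann classes. Ann. of Math. \textbf{198} (2023), 1229--1260.

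\bibitem{CGPT2} J.M. Conde-Alonso, A.M. Gonz\'alez-P\'erez, J. Parcet and E. Tablate, A H\"ormander-Mikhlin theorem for higher rank simple Lie groups. arXiv:2201.08740.

\bibitem{Cow} M. Cowling, The Kunze-Stein phenomenon. Ann. of Math. \textbf{107} (1978), 209--234.

\bibitem{GPPW} A.M. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia and S. Wang, Radial Schur multipliers on trees and the failure of Fourier-Schur transference. arXiv:2610.15881.

\bibitem{GPX} A.M. Gonz\'alez-P\'erez, J. Parcet and R. Xia, Noncommutative Cotlar identities for groups acting on tree-like structures. arXiv:2209.05298.

\bibitem{H} U. Haagerup, An example of a nonnuclear $C^*$-algebra, which has the metric approximation property. Invent. Math. \textbf{50} (1979), 279--293.

\bibitem{Hahn} L.-S. Hahn, On multipliers of $p$-integrable functions. Trans. Amer. Math. Soc. \textbf{128} (1967), 321--335.

\bibitem{Ho} L. H\"ormander, Estimates for translation invariant operators in $L^p$ spaces. Acta Math. \textbf{104} (1960), 93--140.

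\bibitem{JMP} M. Junge, T. Mei and J. Parcet, Smooth Fourier multipliers on group von Neumann algebras. Geom. Funct. Anal. \textbf{24} (2014), 1913--1980.

\bibitem{LdlS} V. Lafforgue and M. de la Salle, Noncommutative $L^p$-spaces without the completely bounded approximation property. Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{Mau} F. Maucourant, Homogeneous asymptotic limits of Haar measures of semisimple linear groups and their lattices. Duke Math. J. \textbf{136} (2007), 357--399.

\bibitem{Mei} T. Mei, Cotlar properties, hyperbolicity, and unconditional Fourier decompositions. arXiv:2408.10949.

\bibitem{MR} T. Mei and \'E. Ricard, Free Hilbert transforms. Duke Math. J. \textbf{166} (2017), 2153--2182.

\bibitem{Mi} S.G. Mikhlin, On the multipliers of Fourier integrals. Dokl. Akad. Nauk SSSR \textbf{109} (1956), 701--703.

\bibitem{Oz} N. Ozawa, Weak amenability of hyperbolic groups. Groups Geom. Dyn. \textbf{2} (2008), 271--280.

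\bibitem{Pan} P. Pansu, Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e 1. Rend. Sem. Mat. Univ. Politec. Torino, special issue (1989), 95--120.

\bibitem{PRS} J. Parcet, \'E. Ricard and M. de la Salle, Fourier multipliers in $SL_n(\R)$. Duke Math. J. \textbf{171} (2022), 1235--1297.

\bibitem{Ti} Y. Tian, Weak $(1,1)$ Schur multipliers and the H\"ormander-Mikhlin-Schur theorem. arXiv:2610.20339.

\bibitem{WXY} S. Wang, R. Xia and G. Yao, Proper cocycles, measure equivalence and $L_p$-Fourier multipliers. arXiv:2506.18320.

\end{thebibliography}

\end{document}
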